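# Arithmetic lattices with boundedly many generators in rank one Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a rank one symmetric space of noncompact type. We prove that the $k$-generated arithmetic lattices in $\operatorname{Isom}(X)$ fall into finitely many commensurability classes. The dimension is arbitrary, and torsion and cusps are allowed. The trace field has degree $O(\log k)$, and the number of classes is at most quasi-polynomial in $k$. We also show that a congruence subgroup needs at least a fixed power of its index as generators. The geometric part of the argument proves Gromov's conjecture that displacement $C\delta\log k$ on a $\delta$-hyperbolic space forces all $k$-generated subgroups to be free.

## 1. Introduction

Cheetham-West, Lee and Miller [CLM] proved that closed arithmetic surface bundles with fibre of fixed genus lie in finitely many cyclic commensurability classes. Their idea is to play the arithmetic Margulis lemma of Frączyk, Hurtado and Raimbault [FHR] against an object of bounded topological complexity. This bounds the degree of the trace field, and finiteness then comes from counting bounded algebraic integers. We apply this idea to a different question.

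> Are there only finitely many commensurability classes of arithmetic hyperbolic orbifolds whose fundamental group is generated by $k$ elements?

### Previous results

In dimension two the answer is classical, by Gauss–Bonnet and Borel's finiteness theorem. In dimension three the following was known.

- Maclachlan and Martin proved finiteness for arithmetic Kleinian groups generated by two elliptic or parabolic elements (see [Ma, Theorem 8.4]). The preprint [Be2] addresses groups generated by torsion.
- Agol [Ag] announced finiteness for two generators, assuming the Salem number conjecture.
- Biringer and Souto [BS] proved finiteness of commensurability classes for closed arithmetic 3-manifolds with $k$ generators and injectivity radius at least $\epsilon$.
- Zevenbergen [Z] recently used the arithmetic Margulis lemma to obtain unconditional finiteness results for closed arithmetic 3-manifolds of bounded rank. I have seen only excerpts of [Z], and I claim no priority for a qualitative degree bound for hyperbolic manifolds.

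I know of no earlier finiteness theorem of this kind in higher dimensions, or for general 3-orbifolds.

### New results

Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space of real dimension at least 3. Put $G=\operatorname{Isom}(X)^\circ$. Throughout, $k\ge2$.

**Theorem A.** There is $C=C(X)$ such that the following hold for every $k$.

1. The trace field of a $k$-generated arithmetic lattice in $\operatorname{Isom}(X)$ has degree at most $C\log k$.
2. There is a list of at most $\exp(C(\log k)^5)$ arithmetic lattices such that every $k$-generated arithmetic lattice in $\operatorname{Isom}(X)$ is conjugate to a finite index subgroup of one of them.

**Theorem B.** Let $\mathbf H\subset\mathrm{GL}_N$ be a simply connected, almost $\mathbb Q$-simple group such that $\mathbf H(\mathbb R)$ is locally isomorphic to the product of $G$ and a compact group. There is $C=C(\mathbf H)$ such that every $k$-generated congruence subgroup of $\mathbf H(\mathbb Z)$ has index at most $k^C$.

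Consequently, $\operatorname{Isom}(X)$ contains only finitely many conjugacy classes of $k$-generated congruence lattices.

Here a congruence lattice is one that contains the image of a congruence subgroup of some such $\mathbf H(\mathbb Z)$.

One cannot drop "finite index subgroup" in Theorem A, because of cyclic covers of fibred 3-manifolds. Both theorems fail in higher rank, where every non-uniform irreducible arithmetic lattice has a 3-generated subgroup of finite index [SV].

The geometric argument also gives the following.

**Theorem C.** There is a universal constant $C$ with the following property. Let a group $\Gamma$ act by isometries on a geodesic $\delta$-hyperbolic space, $\delta>0$. If $d(x,\gamma x)>C\delta\log k$ for all $x$ and all $\gamma\neq1$, then every $k$-generated subgroup of $\Gamma$ is free.

Gromov stated this exponential freeness bound in [Gr1, 5.3.A]. He later recast it as a conjecture, open even for hyperbolic 3-manifolds [Gr2, §2.4]. The best general bounds I know require displacement of order $\delta k\log k$ [Gr2, AD]. Exponential bounds were known along certain towers of 3-manifolds [Be1, BD].

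### Method and conventions

The fibre surface of [CLM] is replaced by a graph of nearly minimal length. This follows White's carrier graphs [Wh] and the Nielsen method of Kapovich and Weidmann [KW]. Lemma 2.1, a hyperbolic version of the classical ball-merging argument, is what makes the bounds logarithmic. In place of 3-manifold topology we use Stuhler–Grayson polygons [Gra] and non-divergence ideas of Kleinbock–Margulis [KM] and Eskin–Margulis [EM].

We rescale every hyperbolic space so that triangles are 1-slim and
$$(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-1 .$$
Then $(x|y)_p\le d(p,[x,y])\le (x|y)_p+2$. Balls and neighbourhoods are closed. The constants $c,C>0$ may change from line to line.

## 2. Clusters of a sparse set

In §§2–3, $X$ is any geodesic hyperbolic space, normalized as above.

For $B\subset X$, the *hull* $J(B)$ is the union of all geodesic segments with both endpoints in $B$. It is 2-quasiconvex.

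Given $S\subset X$, define the *assembled* subsets of $S$ recursively. Singletons are assembled. If $B_1,B_2$ are assembled and $d(J(B_1),J(B_2))<10$, then $B_1\cup B_2$ is assembled. Lying in a common assembled set is an equivalence relation on $S$, and we call its classes *clusters*. The following facts are immediate.

- Hulls of distinct clusters are at distance at least 10.
- Isometries preserving $S$ permute its clusters.
- If $S\subset S'$, each cluster of $S$ lies in a cluster of $S'$.
- A cluster, regarded as a set in its own right, has only one cluster.

**Lemma 2.1.** Let $S$ be the union of a family $\mathcal A$ of sets $A$ satisfying $J(A)=A$. Let $N\ge2$ and $D=500\log_2N$. Suppose that for every $p\notin S$ the ball $B(p,4D)$ meets at most $N$ members of $\mathcal A$. Then the hull of every cluster lies in the $D$-neighbourhood of $S$.

*Proof.* It suffices to prove this for assembled sets, which we do by induction on the assembly. Let $B=B_1\cup B_2$. Call $B$ and the sets used to assemble it the *pieces*, and assume the claim for all earlier pieces.

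By slimness of quadrilaterals, $J(B)$ lies within 7 of $J(B_1)\cup J(B_2)$. So the hull of every piece lies within $D+7$ of $S$. Suppose that some $p\in J(B)$ has $d(p,S)>D$. All Gromov products below are based at $p$.

Put $q(x,y)=2^{-(x|y)/2}$. Let $\rho(x,y)$ be the infimum of $\sum q(x_{i-1},x_i)$ over chains from $x$ to $y$ with at least one link. Then $\rho$ is symmetric and satisfies the triangle inequality, although $\rho(x,x)>0$. Moreover,
$$q/2\le\rho\le q.$$
This is Frink's chain lemma. To prove it, split a chain at a link with at most half the total on either side, and induct using $q(x,w)\le2\max\{q(x,y),q(y,z),q(z,w)\}$.

Diameters below refer to $\rho$. Put $\theta=2^{1-D/2}$. Let $A_1,\dots,A_m$, with $m\le N$, be the members of $\mathcal A$ meeting $B(p,4D)$. Each has diameter at most $\theta$, because its hull misses $B(p,D)$.

Call a piece *far* if $(x|y)\ge2D+6$ for all its points $x,y$. A far piece also has diameter at most $\theta$.

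*Step 1. Every point $x$ of a piece that is not far is within $\rho$-distance $\theta$ of a point of some $A_i$.*

This is clear if $d(p,x)\le2D+9$. Otherwise, hyperbolicity gives $y$ in the piece with $(x|y)<2D+7$. Let $x'$ be the first point of $[x,y]$ at distance $2D+9$ from $p$. Then $(x|x')\ge2D+7$.

Choose $a\in S$ with $d(a,x')\le D+8$. Then $(x'|a)\ge D+1$, so $(x|a)\ge D$. Also $d(p,a)\le4D$, so $a$ lies in some $A_i$.

*Step 2. If $A,A'\subset X$ and $d(J(A),J(A'))<10$, then*
$$\operatorname{diam}(A\cup A')^{1/200}\le\operatorname{diam}(A)^{1/200}+\operatorname{diam}(A')^{1/200}.\tag{1}$$

Assume $\operatorname{diam}A'\le\operatorname{diam}A$. Take $u\in[a_1,a_2]$ and $v\in[a_1',a_2']$ with $a_i\in A$, $a_i'\in A'$ and $d(u,v)<10$. By hyperbolicity, some $a\in\{a_1,a_2\}$ has $(a|u)\ge d(p,u)-1$. Choose $a'$ likewise for $v$. Then
$$(a|a')\ge d(p,v)-13\ge(a_1'|a_2')-13 .$$
Thus $\rho(a,a')\le2^{15/2}\operatorname{diam}A'$, and so
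$$\operatorname{diam}(A\cup A')\le\operatorname{diam}A+200\operatorname{diam}A'.$$
Now (1) follows from $(1+200z)^{1/200}\le1+z\le1+z^{1/200}$ for $0\le z\le1$.

*Step 3.* Let $A_i^+$ be the set of points within $\rho$-distance $2\theta$ of a point of $A_i$. It has diameter at most $5\theta$. Starting from the sets $A_i^+$, repeatedly replace two sets whose hulls are less than 10 apart by their union. We end with sets $W_j$ whose hulls are pairwise at least 10 apart. By (1),
$$\operatorname{diam}W_j\le5\theta N^{200}=10N^{-50}<\tfrac12 .$$

We claim that every piece that is not far lies in a single $W_j$. For singletons this is Step 1. Suppose the piece was formed as $B'\cup B''$. If $B'$ is not far, it lies in some $W_j$ by induction. If $B'$ is far, it lies in some $A_i^+$, by its diameter bound and Step 1 applied to $B'\cup B''$. The same holds for $B''$. The hulls of $B'$ and $B''$ are less than 10 apart, so both lie in the same $W_j$. This proves the claim.

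Since $p\in J(B)$, there are $x,y\in B$ with $(x|y)=0$. So $B$ is not far and $\operatorname{diam}B\ge1/2$. This is a contradiction. ∎

## 3. Splitting a group along clusters

**Lemma 3.1.** Let a $k$-generated group $\Gamma$ act on $X$ by isometries. Let $S$ be an invariant set containing every $x$ such that $d(x,\gamma x)\le20$ for some $\gamma\ne1$. Then one can add at most $600k^3$ orbits to $S$ to obtain a set $S'$ with the following property: $\Gamma$ acts on a tree, freely on the edges, so that every nontrivial vertex stabilizer preserves a cluster of $S'$.

*Proof.* A *network over $S$* is a connected $\Gamma$-graph with finite quotient, on whose unoriented edges $\Gamma$ acts freely, together with the following equivariant data.

- Each vertex is declared *light* or *heavy*. Light vertices have trivial stabilizer.
- A light vertex $v$ is assigned a one-point set $Z_v\subset X$.
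- A heavy vertex $v$ is assigned a cluster of $S$, whose hull we call $Z_v$.
- An edge from $v$ to $w$ is assigned a geodesic segment, possibly degenerate, from a point of $Z_v$ to a point of $Z_w$.

The *length* of a network is the sum of the lengths of its edge orbits. Its *complexity* is $2b+I$, where $b$ is the first Betti number of the quotient and $I$ is the number of heavy orbits. A Cayley graph gives a network of complexity $2k$.

Suppose we have a network of complexity at most $2k$. Among networks over $S$ of no greater complexity, choose one whose length is within 1 of the infimum.

Deleting light vertices of valence one and suppressing those of valence two increases neither length nor complexity. So we may assume that all light vertices have valence at least three, or that there is at most one edge orbit. An Euler characteristic count shows that there are at most $6k$ edge orbits.

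Put $Q=12k+2$, $s=Q+10$ and $\ell=2s+20$. Call an edge *short* if its length is at most $\ell$, and *long* otherwise. The *short subgraph* consists of all vertices and all short edges.

**Case 1. In the quotient, some component $\Theta$ of the short subgraph contains a cycle or two heavy vertices.**

Add to $S$ the orbits of points spaced at most 1 apart along the edges of $\Theta$, endpoints included. This adds at most $6k(\ell+2)$ orbits.

Consider a component of the preimage of $\Theta$. Its new points and the old clusters of its heavy vertices all lie in one new cluster. Collapse the component to a heavy vertex carrying that cluster. Give every other heavy vertex the new cluster containing its old one. We obtain a network over the enlarged set, of strictly smaller complexity, and we start again.

Case 1 occurs at most $2k$ times. In total it adds at most $12k^2(\ell+2)\le600k^3$ orbits. Eventually we reach the following case, in which we still write $S$ for the enlarged set.

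**Case 2. In the quotient, every component of the short subgraph is a tree with at most one heavy vertex.**

We show that the network is a tree, which proves the lemma.

A component $T$ of the short subgraph upstairs is of one of two kinds. Either it is a tree with at most $6k$ edges and trivial stabilizer, or it is one heavy vertex with trees of at most $6k$ edges attached.

Let $|T|\subset X$ be the union of its segments and its sets $Z_v$. Any two points of $|T|$ are joined by a concatenation of at most $12k+1$ segments lying within 2 of $|T|$. Hence $|T|$ is $Q$-quasiconvex.

Parametrize oriented edges by arclength. Let $e,f$ be distinct oriented long edges starting in $T$.

**(a)** *For all $t$, $d(e(t),|T|)\ge t-1$.*

Otherwise, reattach the initial end of $e$ equivariantly at a better point of $|T|$, subdividing a short edge if necessary. This preserves connectedness and complexity, and saves more than 1 in length.

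**(b)** *We have $d(e(s),f(s))>5$.*

Suppose not. First assume that $f\notin\Gamma e$ as an oriented edge. Subdivide the orbit of $e$ by a light vertex $w$ at $e(s)$. Let $f'$ be the initial edge of $f$ after this subdivision. So $f'=f$, unless $f$ is a translate of the reverse of $e$. In either case $f'$ has length at least $s$.

Move the initial end of $f'$ to $w$, equivariantly, and straighten it. The old initial vertex is joined to $w$ through $T$ and $e[0,s]$, and this path avoids the orbit of $f'$. So connectedness and complexity are preserved. The length drops by at least $s-5>1$, a contradiction.

Now assume $f=\gamma e$. Then $\gamma\ne1$ stabilizes $T$, so it fixes a heavy vertex $v\in T$. Put $x=e(s)$. Then $d(x,\gamma x)\le5$, and $d(x,Z_v)>5$ by (a). Pick $z\in Z_v$, and let $y_0$ be the first point of $[x,z]$ at distance 5 from $Z_v$.

A point $y\in[x,y_0]$ is not within 2 of $[z,\gamma z]$, since $Z_v$ is 2-quasiconvex. So $y$ is within 2 of $[x,\gamma x]$ or of $\gamma[x,z]$. These give $d(y,\gamma y)\le19$ and $d(y,\gamma y)\le9$ respectively. Thus $[x,y_0]\subset S$.

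This segment lies in a single cluster, which comes within 5 of $Z_v$. It is therefore the cluster of $v$. So $x\in Z_v$, a contradiction.

**(c)** *The point $e(s)$ is within 2 of any geodesic joining the midpoints of $e$ and $f$.*

Consider the quadrilateral formed by these midpoints and $e(0),f(0)$. By (a) and quasiconvexity, $e(s)$ is not within 2 of $[e(0),f(0)]$. If it were within 2 of some $f(s')$, then (a) would give $|s-s'|\le3$, contradicting (b). This proves (c).

Suppose now that the network contains an embedded cycle. The cycle contains a long edge, since each $T$ is a tree. Traverse it repeatedly, and let $x_0,x_1,\dots$ be the midpoints of the successive long edges. Let $u_i^-$ and $u_i^+$ be the points of the $i$-th long edge at distance $s$ from its start and its end.

We have $d(x_i,u_i^\pm)\ge10$, so (c) gives $(u_i^\pm|x_{i\pm1})_{x_i}\ge8$. Since $(u_i^-|u_i^+)_{x_i}=0$, it follows that
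$$d(x_i,x_{i+1})\ge8,\qquad(x_{i-1}|x_{i+1})_{x_i}\le2 .$$

By induction, $(x_0|x_{i+1})_{x_i}\le3$. Indeed, the previous case gives $(x_0|x_{i-1})_{x_i}\ge5$, and hyperbolicity then gives the next case. Hence $d(x_0,x_{i+1})\ge d(x_0,x_i)+2$. This is impossible for a periodic sequence. ∎

### Proof of Theorem C

We may assume that $\Gamma$ is $k$-generated. Put $N=600k^3$ and $D=500\log_2N$. We show that $\Gamma$ is free if all displacements exceed $8D$.

The group $\Gamma$ is torsion-free, because a finite group moves a quasi-centre of an orbit by at most 20.

Apply Lemma 3.1 with $S=\emptyset$. By Bass–Serre theory, $\Gamma$ is a free product of a free group and subgroups preserving clusters of $S'$. So it suffices to show that the stabilizer $\Gamma_B$ of a cluster $B$ is free.

A ball of radius $4D$ contains at most one point of each orbit, hence at most $N$ points of $B$. Lemma 2.1, applied to $B$ as a union of points, shows that $J(B)$ lies within $D$ of $B$.

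Form a graph by joining points of $B$ at distance at most $4D$. Two points of $B$ at distance at most $jD$ are joined by a path with at most $j$ edges. So the graph is connected, locally finite and quasi-isometrically embedded in $X$. The group $\Gamma_B$ acts on it properly and cocompactly. Hence $\Gamma_B$ is a hyperbolic group whose boundary is the limit set of $B$.

Fix $o\in B$. At most $N^{j+1}$ points $b\in B$ lie within $(j+1)D$ of $o$. Every $x\in B$ with $d(o,x)\ge jD$ satisfies $(x|b)_o\ge(j-1)D$ for one of them.

Give the boundary the visual metric comparable to $2^{-(\cdot|\cdot)_o/2}$. For every $j$, the limit set is covered by $N^{j+1}$ sets of diameter $O(2^{-jD/2})=O(N^{-250j})$. It therefore has Hausdorff 1-measure zero, so it is totally disconnected.

A hyperbolic group with totally disconnected boundary is virtually free [GH, Ch. 7]. Being torsion-free, $\Gamma_B$ is free by Stallings' theorem. ∎

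## 4. Covering the thin part of a lattice

From now on $X$ and $G$ are as in the introduction. Fix $o\in X$, with stabilizer $G_o$ and Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Recall that $\operatorname{Isom}(X)=\operatorname{Aut}(\mathfrak g)$.

A *Euclidean module* is a finite-dimensional real representation of $G$ with an inner product for which $G_o$ acts orthogonally and $\mathfrak p$ acts symmetrically. It is an orthogonal sum of irreducible modules, and on each of these the inner product is unique up to scale. Put
$$\|w\|_{go}=\|g^{-1}w\|.$$
We write $w'$ for the component of $w$ orthogonal to the $G$-fixed vectors.

Fix a finite set $\mathcal R$ of irreducible representations containing $\mathfrak g$. In this section, all nontrivial constituents of all modules lie in $\mathcal R$. Constants depend only on $X$ and $\mathcal R$, and not on multiplicities.

Along a geodesic, $\|w\|_x^2$ is a nonnegative combination of exponentials. Hence it is convex, and $\log\|w\|_x$ is $L$-Lipschitz for a constant $L$.

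A *basic set* is a nonempty set $\{x:\|w\|_x\le T\}$ with $w'\ne0$. It is closed and convex, and it is also a sublevel set of $\|w'\|_x$.

**Lemma 4.1.** There are $c,C>0$ with the following property. Let $N\ge2$, $p\in X$ and $s\ge C\log N$. Given at most $N$ vectors $w_i$, there is $q\in X$ with $d(p,q)=s$ and $\|w_i'\|_q\ge e^{cs}\|w_i'\|_p$ for all $i$.

*Proof.* We may assume $p=o$, $w_i=w_i'$ and $\|w_i\|=1$. Fix a unit vector $Y\in\mathfrak p$. Let $\Pi$ be the projection onto the sum of the positive eigenspaces of $Y$. Let $2c$ be the least positive eigenvalue of $Y$ occurring in $\mathcal R$. For $u\in G_o$ and $q=u^{-1}\exp(-sY)o$,
$$\|w\|_q\ge e^{2cs}F_w(u)^{1/2},\qquad\text{where } F_w(u)=\|\Pi uw\|^2 .$$

Let $w$ be a unit vector in a nontrivial irreducible module. Then $F_w\not\equiv0$. Otherwise the Cartan decomposition of $G$ would make $Gw$ bounded, so $G$ would have bounded image.

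Every $F_{w_i}$ is a convex combination of such nonnegative functions. So the $F_{w_i}$ lie in a fixed compact set of nonzero analytic functions on the connected group $G_o$.

Parametrize a subset of $G_o$ with nonempty interior by a product of circle subgroups. The $F_{w_i}$ become trigonometric polynomials of bounded degree, with suprema bounded below. By the Remez inequality, the parameter set where $F_{w_i}<\eta$ has measure at most $C\eta^\alpha$, for uniform $C,\alpha>0$.

Hence some $u$ satisfies $F_{w_i}(u)\ge N^{-C}$ for all $i$. The lemma follows. ∎

**Proposition 4.2.** Let $\Gamma<G$ be a $k$-generated lattice. Let $\mathcal A$ be a $\Gamma$-invariant family of basic sets with union $S\ne X$. Let $N\ge2$ and $r>0$, and assume:

1. $S$ contains every $x$ such that $d(x,\gamma x)\le20$ for some $\gamma\ne1$;
2. for every $p\notin S$, the ball $B(p,r)$ meets at most $N$ members of $\mathcal A$, and at most $N$ elements $\gamma\in\Gamma$ satisfy $d(p,\gamma p)\le2r$.

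Then $r\le C\log(kN)$.

*Proof.* Apply Lemma 3.1. Since $\dim X\ge3$, the lattice $\Gamma$ is one-ended, whether or not it is cocompact. So it fixes a vertex of the tree, and hence preserves a cluster $B$ of $S'$. The limit set of $\Gamma$ is all of $\partial X$, so $J(B)$ is dense in $X$.

Let $\mathcal A'$ consist of $\mathcal A$ and the added points. By hypothesis 2, for $p\notin S$ the ball $B(p,r)$ meets at most $N'=601k^3N$ members of $\mathcal A'$. Put $D=500\log_2N'$. We may assume $r\ge4D$. Lemma 2.1 then shows that every point of $X$ is within $D$ of $S'$.

Fix $p\notin S$. For each $A\in\mathcal A'$ meeting $B(p,r)$, there is a vector $w=w'\neq0$ with $\|w\|_z\le\|w\|_p$ for all $z\in A$. For a basic set, this holds because $p\notin A$. For a point $z$, it holds because the norms $\|\cdot\|_z$ and $\|\cdot\|_p$ on $\mathfrak g$ define the same volume.

Apply Lemma 4.1 to these vectors, with $s$ a sufficiently large constant multiple of $\log N'$. The resulting point $q$ is at distance at least $cs/L\ge D+1$ from all these members. It is at distance at least $r-s$ from all other members. Therefore $r\le s+D\le C\log(kN)$. ∎

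## 5. The degree of the trace field

We recall the standard description of an arithmetic lattice $\Gamma<G$. Let $K$ be its adjoint trace field, which is the invariant trace field when $X=\mathbb H^3$. Put $d_K=[K:\mathbb Q]$.

There is an absolutely simple Lie algebra $V$ over $K$, embedded in $\mathfrak g$ as a $\mathbb Q$-subalgebra, such that
$$V\otimes_{\mathbb Q}\mathbb R=\mathfrak g\oplus\mathfrak c$$
with $\mathfrak c$ compact. The dimension $n_0=\dim_KV$ depends only on $X$.

The group $\Gamma$ acts $K$-linearly on $V$ and preserves an $\mathcal O_K$-lattice. It is Zariski dense in $\operatorname{Res}_{K/\mathbb Q}\operatorname{Aut}(V)^\circ$. If $d_K>2$, it is cocompact. For a lattice in $\operatorname{Isom}(X)$, we use the data of its intersection with $G$, which has bounded index.

**Arithmetic Margulis lemma** [FHR, Theorem 3.1]. There is $\varepsilon=\varepsilon(X)>0$ such that, for every arithmetic lattice $\Gamma<G$ and every $p\in X$, the elements $\gamma$ with $d(p,\gamma p)\le\varepsilon d_K$ generate a virtually nilpotent group.

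### Proof of Theorem A(1)

We may assume that $\Gamma<G$ and that $d_K$ is large. Put $R=\varepsilon d_K$. We first show that, for every $p$,
$$\#\{\gamma\in\Gamma:d(p,\gamma p)\le R\}\le N:=d_K^{\,C}.\tag{2}$$

By Jordan's theorem, a finite subgroup of $\mathrm{GL}_{n_0}(K)$ has an abelian subgroup of bounded index. The eigenvalues of its elements are roots of unity of degree at most $n_0d_K$, hence of order at most $2(n_0d_K)^2$. Diagonalizing the abelian subgroup shows that finite subgroups of $\Gamma$ have order at most $d_K^C$.

The characteristic polynomial over $\mathbb Q$ of a loxodromic element acting on $V$ is integral of degree $n_0d_K$. Its logarithmic Mahler measure is positive and at most a constant times the translation length. Dobrowolski's theorem [Do] bounds it below by $c(\log n_0d_K)^{-3}$. In particular, translation lengths are at least $c/d_K$.

The elements in (2) generate a virtually nilpotent subgroup of a cocompact lattice. Such a group is finite, or it acts discretely on a geodesic with finite kernel. Projecting $p$ to that geodesic and using the two bounds above gives (2).

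Let $G$ act on $\operatorname{End}(\mathfrak g)$ by conjugation. The fixed vectors are the scalars, which are complex when $X=\mathbb H^3$. For $g\in G$ put $w_g=(\operatorname{Ad}g)'$.

The function $g\mapsto\|w_g\|$ is continuous and vanishes only at 1. It is proper, because $\det\operatorname{Ad}g=1$ bounds the scalar part in terms of $w_g$. Also $\|w_\gamma\|_{go}=\|w_{g^{-1}\gamma g}\|$. So there are constants $T,T'$ with
$$d(x,\gamma x)\le20\ \Longrightarrow\ \|w_\gamma\|_x\le T\ \Longrightarrow\ d(x,\gamma x)\le T'.$$

Let $\mathcal A$ consist of the nonempty sets $\{x:\|w_\gamma\|_x\le T\}$ with $\gamma\in\Gamma\setminus\{1\}$. By (2), hypotheses 1 and 2 of Proposition 4.2 hold with $r=(R-T')/2$.

It remains to check that $S\ne X$. By the Kazhdan–Margulis theorem, some conjugate of $\Gamma$ meets a fixed identity neighbourhood trivially. So there is a point $p$ with $\|w_\gamma\|_p\ge c_0$ for all $\gamma\ne1$, where $c_0=c_0(X)>0$.

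Apply Lemma 4.1 to the vectors $w_\gamma$ of the nontrivial elements counted in (2). We get a point $q$ at distance $s=O(\log d_K)$ from $p$ at which all of them have norm greater than $T$. Every other nontrivial element moves $q$ by more than $R-2s>T'$. Thus $q\notin S$.

Proposition 4.2 gives $\varepsilon d_K-T'\le C\log(kd_K^C)$. Hence $d_K\le C\log k$. ∎

## 6. A balanced point in the thin part

Let $W$ be a Euclidean module of dimension $n\ge2$. Assume that the nontrivial constituents of all its exterior powers lie in $\mathcal R$. Let $\mathcal L\subset W$ be a $\mathbb Z$-lattice of full rank.

Suppose that a lattice $\Gamma<G$ has a linear action on $W$ that preserves $\mathcal L$ and satisfies
$$\|\gamma\cdot w\|_{\gamma x}=\|w\|_x .$$
This action need not be the restriction of the $G$-action. In our applications the two differ by the action of compact factors.

Call a subspace $U$ *rational* if it is spanned by vectors of $\mathcal L$. Let $h_x(U)$ be the logarithm of the covolume of $U\cap\mathcal L$ for $\|\cdot\|_x$, with $h_x(0)=0$. Thus $h_x(U)=\log\|w_U\|_x$, where $w_U$ is the wedge of a basis of $U\cap\mathcal L$.

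For each $x$, only finitely many $U$ have $h_x(U)$ below a given bound. We also have the standard inequality [Gra]
$$h_x(U_1\cap U_2)+h_x(U_1+U_2)\le h_x(U_1)+h_x(U_2).\tag{3}$$

For subspaces, "invariant" will mean $G$-invariant. If $U$ is invariant, then $h_x(U)=h(U)$ is independent of $x$. Otherwise $w_U'\ne0$.

Let $P:[0,n]\to\mathbb R$ be the largest convex function satisfying $P(\dim U)\le h(U)$ for all invariant rational $U$.

**Proposition 6.1.** Suppose $\Gamma$ is $k$-generated. Then there are $1\le t\le C\log(kn)$, $x\in X$ and $\gamma\in\Gamma\setminus\{1\}$ such that $d(x,\gamma x)\le t$ and
$$h_x(U)\ge P(j)-tj(n-j)\tag{4}$$
for every $j$ and every rational $U$ of dimension $j$. The constant $C$ depends only on $X$ and $\mathcal R$.

*Proof.* Choose $r\ge10$, of size $O(\log kn)$, exceeding the bound of Proposition 4.2 for $N=n$. Let $s=O(\log n)$ be admissible in Lemma 4.1 for $n$ vectors. Put $t=(L+2)(r+s)+1$. For rational $U$ of dimension $j$, define
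$$f_x(U)=h_x(U)-P(j)+tj(n-j),\qquad\mu(x)=\min_Uf_x(U).$$
Invariant subspaces have $f_x(U)\ge0$, and $f_x(0)=0$.

If $U_1,U_2$ are not nested, then (3) and convexity of $P$ give
$$f_x(U_1\cap U_2)+f_x(U_1+U_2)\le f_x(U_1)+f_x(U_2)-2t .$$
It follows that
$$\mathcal F(x)=\{U:f_x(U)<\mu(x)+t\}$$
is a chain. In particular it has fewer than $n$ non-invariant members.

Let $\mathcal A$ consist of the nonempty sets $A_U=\{x:f_x(U)\le0\}$ with $U$ non-invariant. This is a $\Gamma$-invariant family of basic sets. Let $S$ be its union.

*We claim that $S\neq X$.* Suppose that $S=X$. Then $\mu(x)$ is always attained by a non-invariant subspace. Put $M=\sup\mu\le0$, and choose $x_0$ with $\mu(x_0)>M-1$.

Obtain $x_{i+1}$ from $x_i$ by Lemma 4.1, applied to the vectors $w_U$ of the non-invariant $U\in\mathcal F(x_i)$. For a non-invariant $U$, there are two possibilities at each step.

- If $U\in\mathcal F(x_i)$, then $f(U)$ increases, and $\|w_U'\|$ is multiplied by at least $e^{cs}$.
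- If $U\notin\mathcal F(x_i)$, then $f_{x_{i+1}}(U)\ge\mu(x_i)+t-Ls\ge\mu(x_i)+1$.

So $\mu(x_i)$ is nondecreasing, and the second possibility gives a value greater than $M$. Consequently, once $f(U)$ exceeds $M$ it stays above $M$. This eventually happens for every non-invariant $U$, since otherwise $\|w_U'\|$ would grow without bound.

Only finitely many $U$ have $f_{x_0}(U)\le M$. Hence $\mu(x_i)>M$ for large $i$, a contradiction. This proves the claim.

If $p\notin S$, then $\mu(p)=0$, which is (4) at $p$. If in addition $A_U$ meets $B(p,r)$, then $f_p(U)\le Lr<t$, so $U\in\mathcal F(p)$. Thus $B(p,r)$ meets at most $n$ members of $\mathcal A$.

Suppose no point outside $S$ were moved at most $2r$ by a nontrivial element of $\Gamma$. Then Proposition 4.2 would apply with $N=n$, contradicting the choice of $r$. So such a point exists, and it is the required $x$. ∎

## 7. Proof of Theorem A(2)

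Let $\Gamma<\operatorname{Isom}(X)$ be a $k$-generated arithmetic lattice, and put $\Gamma_0=\Gamma\cap G$. Take $K$ and $V$ as in §5. By part (1),
$$n:=\dim_{\mathbb Q}V=n_0d_K\le C\log k.$$

Let $\Gamma_1$ be the kernel of the action of $\Gamma_0$ on an invariant $\mathcal O_K$-lattice modulo 3. It is torsion-free by Minkowski's lemma. Its index is at most $3^{n_0^2d_K}\le k^C$, so it is generated by at most $k^C$ elements.

### A canonical lattice in $V$

Let $\kappa$ be the Killing form of $V$ over $K$. Define $\pi:\operatorname{End}_K(V)\to V$ by
$$\kappa(\pi(a),y)=\operatorname{tr}_K(a\circ\operatorname{ad}y)\quad\text{for all }y\in V.$$
Then $\pi(\operatorname{ad}y)=y$. The same formula on $\mathfrak g$ gives an $\operatorname{Aut}(\mathfrak g)$-equivariant extension of $\pi$. We write $\pi(\gamma)$ for $\pi(\operatorname{Ad}\gamma)$.

If $\gamma\in\Gamma_0$ has infinite order, then
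$$\pi(\gamma^j)\ne0\quad\text{for some }0\le j<n_0.\tag{5}$$
Indeed, these powers span the algebra $K[\operatorname{Ad}\gamma]$. This algebra contains the Lie algebra of the Zariski closure of $\langle\operatorname{Ad}\gamma\rangle$, which is a nonzero subspace of $\operatorname{ad}V$.

Let $\mathcal L$ be the $\mathbb Z$-span of $\pi(\Gamma_0)$. It is $\Gamma$-invariant. It is finitely generated, because $\Gamma_0$ preserves a lattice in $V$. By (5) and Zariski density, its $\mathbb Q$-span is a nonzero ideal, hence all of $V$.

### Integrality

Let $\kappa_{\mathbb Q}=\operatorname{Tr}_{K/\mathbb Q}\circ\kappa$. We claim that there is an integer $m=m(X)\ge1$ with
$$m\,\kappa_{\mathbb Q}(a,b)\in\mathbb Z,\qquad m\,\kappa_{\mathbb Q}([a,b],c)\in\mathbb Z\qquad\text{for all }a,b,c\in\mathcal L.\tag{6}$$

Let $\mathbf G$ be the split adjoint $\mathbb Q$-group of the type of $V$. The functions $\kappa(\pi g_1,\pi g_2)$ and $\kappa([\pi g_1,\pi g_2],\pi g_3)$ on $\mathbf G^3$ are regular, conjugation-invariant and defined over $\mathbb Q$.

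By Vinberg's theorem [Vi], the morphism $\mathbf G^3/\!/\mathbf G\to\mathrm{GL}_{n_0}^3/\!/\mathrm{GL}_{n_0}$ is finite. The coordinate ring of the target is generated by traces of words in the $g_i^{\pm1}$ [Pr]. So both functions are integral over the $\mathbb Q$-algebra generated by these traces.

After multiplication by a fixed integer $m$, they are integral over the ring generated by the traces. Traces of elements of $\Gamma_0$ are algebraic integers. Taking $\operatorname{Tr}_{K/\mathbb Q}$ and using multilinearity gives (6).

### A short basis

Put $W=V\otimes\mathbb R=\mathfrak g\oplus\mathfrak c$, with $G$ acting trivially on $\mathfrak c$. Use the inner product given by the Killing form and the Cartan involution. The natural action of $\Gamma_1$ satisfies the hypotheses of §6. The nontrivial constituents of the exterior powers of $W$ are those of the exterior powers of $\mathfrak g$. So the constants in §6 depend only on $X$.

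An invariant subspace of $W$ either lies in $\mathfrak c$ or contains $\mathfrak g$. Since $V\cap\mathfrak c=0$, a rational subspace of the first kind is zero. Taking $\kappa_{\mathbb Q}$-orthogonal complements, a rational subspace of the second kind is $W$. Therefore $P(j)=jh/n$, where $h=h(W)$.

Apply Proposition 6.1 to $\Gamma_1$. We obtain $t\le C\log k$, a point $x$, and an element $\gamma$ of infinite order with $d(x,\gamma x)\le t$.

Consider the nonzero vector $\pi(\gamma^j)\in\mathcal L$ given by (5). At $x$, its component in $\mathfrak g$ has norm at most $e^{Ct}$. Its component in each simple factor of $\mathfrak c$ has bounded norm. So its norm is at most $k^C$. Applying (4) to the line it spans gives
$$h/n\le C\log k+tn\le C(\log k)^2 .$$

Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $\mathcal L$ at $x$. Apply (4) to the span of independent vectors realizing the first $n-1$ minima. Together with Minkowski's second theorem, this gives
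$$\sum_{i<n}\log\lambda_i\ge\frac{n-1}{n}h-tn,\qquad\sum_{i\le n}\log\lambda_i\le h+\frac n2\log n .$$
Hence $\log\lambda_n\le C(\log k)^2$. So $\mathcal L$ has a basis $e_1,\dots,e_n$ with
$$\|e_i\|_x\le n\lambda_n\le\exp(C(\log k)^2).$$

### Counting

By (6), the $n^2+n^3$ numbers
$$m\,\kappa_{\mathbb Q}(e_i,e_j),\qquad m\,\kappa_{\mathbb Q}([e_i,e_j],e_l)$$
are integers. They have absolute value at most $\exp(C(\log k)^2)$.

Since $\kappa_{\mathbb Q}$ is nondegenerate, these integers determine the structure constants. So they determine the pair $(V,\mathcal L)$, a $\mathbb Q$-Lie algebra with a lattice, up to isomorphism. As $n\le C\log k$, at most $\exp(C(\log k)^5)$ pairs occur.

The group $\operatorname{Aut}(V,\mathcal L)$ is discrete in $\operatorname{Aut}(\mathfrak g)\times\operatorname{Aut}(\mathfrak c)$, and the second factor is compact. So its projection $\Lambda$ to $\operatorname{Isom}(X)$ is discrete. It contains $\Gamma$, necessarily with finite index, and is therefore an arithmetic lattice.

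Finally, $\mathfrak g$ is the unique noncompact simple ideal of $V\otimes\mathbb R$. So the pair $(V,\mathcal L)$ determines $\Lambda$ up to conjugacy. These groups $\Lambda$ form the required list. ∎

## 8. Proof of Theorem B

Constants may now depend on $\mathbf H\subset\mathrm{GL}_N$. Write $H_p=\mathbf H(\mathbb Z_p)$, and write $H_p(p^j)$ for its principal congruence subgroups. An open subgroup has *level* $p^j$ if $j\geq 0$ is least such that it contains $H_p(p^j)$.

**Approximation theorem** (Finis–Lapid [FL]). There are $J_0\ge1$ and $\epsilon>0$, independent of $p$, with the following property. Every open subgroup of $H_p$ of level $p^j$ has a subgroup of index at most $J_0$ contained in
$$(\mathbf Y(\mathbb Q_p)\cap H_p)\,H_p(p^{\lceil\epsilon j\rceil})$$
for some proper connected $\mathbb Q_p$-subgroup $\mathbf Y$ of $\mathbf H$.

Let $\tau$ be the sum of the tensor powers of degree at most $b$ of the given representation of $\mathbf H$. For an algebraic subgroup $\mathbf Y$, the dimension of the span of $\tau(\mathbf Y)$ is the affine Hilbert function of $\mathbf Y$. It is invariant under conjugation and grows like $b^{\dim\mathbf Y}$.

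Over $\mathbb C\cong\overline{\mathbb Q}_p$, the maximal proper connected subgroups of $\mathbf H$ form finitely many conjugacy classes. We can therefore fix $b$ so that
$$J_0\dim\operatorname{span}\tau(\mathbf Y)<\dim\operatorname{span}\tau(\mathbf H)\tag{7}$$
for every proper connected $\mathbf Y$.

Let $\Gamma$ be a $k$-generated congruence subgroup. Intersecting with the principal congruence subgroup of level 3 changes the index and the bound on the number of generators by bounded factors. So we may assume that $\Gamma$ is torsion-free. It then embeds in $G$ as a lattice.

Let $W$ be the real span of $\tau(\mathbf H(\mathbb R))$, and put $n=\dim W$. Let $W_{\mathbb Z}$ be the lattice of integer matrices in $W$, and let $\mathcal L$ be the $\mathbb Z$-span of $\tau(\Gamma)$. By Zariski density, $M=[W_{\mathbb Z}:\mathcal L]$ is finite.

### Step 1. We have $M\le k^C$.

The noncompact factor of $\mathbf H(\mathbb R)$ acts on $W$ by conjugation, and this action factors through $G$. Take the Hilbert–Schmidt norm of an inner product that is adapted to the Cartan decomposition and invariant under the compact factor. The norms $\|\cdot\|_x$ are then submultiplicative, and conjugation by $\Gamma$ satisfies the hypotheses of §6.

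Take $t\le C\log k$, $x$ and $\gamma$ from Proposition 6.1. Let $\lambda_i$ be the successive minima of $\mathcal L$ at $x$, and put $\sigma(j)=\sum_{i\le j}\log\lambda_i$.

By Minkowski's second theorem, the least value of $h_x$ in dimension $j$ is $\sigma(j)+O(1)$. Since $\sigma$ is convex, $P\ge\sigma-O(1)$. Together with (4), this gives $|P-\sigma|\le C_1t$.

Suppose that $\log(\lambda_{j+1}/\lambda_j)>C_2t$, where $C_2$ is sufficiently large. We claim that the span of the lattice vectors of norm at most $\lambda_j$ is invariant.

Indeed, $P$ then has a corner at $j$. So some invariant rational $U$ of dimension $j$ has $h(U)=P(j)\le\sigma(j)+C_1t$. On the other hand, every $j$-dimensional rational subspace other than that span has last minimum at least $\lambda_{j+1}$. Its value of $h_x$ is therefore at least $\sigma(j)+C_2t-O(1)$. So $U$ is that span, as claimed.

Choose $C_3>C_2$ with $\|\tau(\gamma)\|_x\le e^{C_3t}$. Let $U_i$ be the span of the lattice vectors of norm at most $\exp(2^iC_3t)$. For some $i\le n$ we have $U_i=U_{i+1}$.

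This subspace contains $\tau(\gamma)$. It is closed under multiplication, because $\mathcal L$ is a ring and the norm is submultiplicative. It is $G$-invariant by the claim. Being rational, it is invariant under conjugation by all of $\mathbf H$, since $\mathbf H$ is almost $\mathbb Q$-simple.

The $\Gamma$-conjugates of $\gamma$ generate a semigroup whose Zariski closure is an infinite normal $\mathbb Q$-subgroup, hence is $\mathbf H$. So $U_i=W$. The covolume of $\mathcal L$ is therefore at most $\exp(n2^nC_3t)$. The covolume of $W_{\mathbb Z}$ does not depend on $x$, so $M\le k^C$.

### Step 2. The local levels.

Let $\Omega$ be the closure of $\Gamma$ in $\prod_pH_p$. It is open by strong approximation. Let $\Omega_p$ be its projection to $H_p$, and let $p^{j_p}$ be the level of $\Omega_p$.

By the approximation theorem and (7), $\tau(\Gamma)$ is contained, modulo $p^{\lceil\epsilon j_p\rceil}$, in a submodule of $W_{\mathbb Z}\otimes\mathbb Z_p$ of smaller rank. Hence $p^{\lceil\epsilon j_p\rceil}$ divides $M$. Therefore
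$$\prod_pp^{j_p}\le M^{1/\epsilon}\le k^C.\tag{8}$$

### Step 3. The global index.

Put $\Xi_p=\Omega\cap H_p$. By Goursat's lemma, $\Omega_p/\Xi_p$ is a quotient of a closed subgroup of $\prod_{q\ne p}\mathrm{GL}_N(\mathbb Z_q)$.

A pro-$p$ subgroup of this product has finite image in each factor. By Jordan's theorem, its derived length is bounded in terms of $N$. Hence, for $j\ge\max(j_p,1)$, a bounded term of the derived series of $H_p(p^j)$ lies in $\Xi_p$.

Let $\mathfrak h$ be the Lie algebra of $\mathbf H$. For $j\ge2$ we have $H_p(p^j)=\exp(p^j\mathfrak h_{\mathbb Z_p})$. Also $[\mathfrak h_{\mathbb Z},\mathfrak h_{\mathbb Z}]$ has finite index in $\mathfrak h_{\mathbb Z}$. Successive approximation by commutators gives a constant $a$, independent of $p$, such that for $j>a$ the closed derived subgroup of $H_p(p^j)$ contains $H_p(p^{2j+a})$. It follows that
$$[H_p:\Xi_p]\le p^{C(j_p+1)}.\tag{9}$$

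Now suppose that $p$ is large and $j_p=0$. We claim that $\Xi_p=H_p$.

If not, $H_p/\Xi_p$ has a simple quotient. For large $p$, the subgroup $H_p(p)$ lies in the Frattini subgroup of $H_p$, and $\mathbf H(\mathbb F_p)$ is a product of quasisimple groups [LS, Window 9]. So this quotient is of Lie type in characteristic $p$.

It is also a composition factor of a subgroup of $\mathrm{GL}_N(\mathbb F_q)$ for some prime $q\ne p$. By Larsen–Pink [LP, Theorem 0.2], such a nonabelian factor has bounded order or is of Lie type in characteristic $q$. For large $p$ both are impossible. This proves the claim.

Since $\Gamma$ is a congruence subgroup, $\Gamma=\mathbf H(\mathbb Z)\cap\Omega$. Combining the claim with (8) and (9) gives
$$[\mathbf H(\mathbb Z):\Gamma]\le\prod_p[H_p:\Xi_p]\le k^C .$$

### The finiteness statement

By Theorem A, it suffices to consider the $k$-generated congruence lattices $\Gamma$ inside one fixed arithmetic lattice $\Lambda$. Let $\mathbf H$ be the simply connected group attached to $\Lambda$. Let $\Delta<G$ be the image of a fixed torsion-free principal congruence subgroup of $\mathbf H(\mathbb Z)$.

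The congruence subgroup $\Gamma\cap\Delta$ has index at most $[\Lambda:\Lambda\cap\Delta]$ in $\Gamma$, so it has boundedly many generators. By the first part of the theorem, it has bounded index in $\Delta$. Hence $\Gamma$ has bounded index in the finitely generated group $\Lambda$. There are only finitely many such subgroups. ∎
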